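\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{mthm}{Theorem}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Cn}{\mathrm{C}(n)}
\newcommand{\Csix}{\mathrm{C}(6)}
\newcommand{\Cmet}{\mathrm{C}'(\frac16)}
\newcommand{\Tfour}{\mathrm{T}(4)}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Euc}{\mathbf{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\disp}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Div}{div}
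\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\bary}{bar}

\title{Nonlinear $\mathrm{C}(n)$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ we construct an infinite hyperbolic group with a finite $\Cn$--$\Tfour$ presentation whose linear representations, in any dimension and over any field, all have finite image. The group fixes a point whenever it acts on a $\CAT$ polyhedral complex or a Hadamard manifold. Thus, unlike $\Cmet$, no condition $\Cn$ implies linearity or the existence of a nonpositively curved polyhedral model.
\end{abstract}

\maketitle

\section{Introduction}

Small-cancellation theory descends from Dehn's work on surface groups, and took its present form with Greendlinger, Lyndon and Schupp \cite{LS77}. Its hypotheses concern the \emph{pieces} of a presentation, which are the words that can be read at two different places in the relators. The \emph{metric} condition $\mathrm C'(\lambda)$ asks that a piece take up less than a fraction $\lambda$ of any relator containing it. The \emph{nonmetric} condition $\Cn$ asks only that no relator be a product of fewer than $n$ pieces, so a single piece may take up nearly all of a relator. For the classical applications the difference hardly matters. For instance, finitely presented $\Cmet$ groups are $\mathrm C(7)$, and finitely presented $\mathrm C(7)$ groups are hyperbolic \cite{GS90}.

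Far more is now known on the metric side. A finitely presented $\Cmet$ group acts properly cocompactly on a $\CAT$ cube complex \cite{Wis04}, and is therefore linear over $\Z$ by work of Agol and Haglund--Wise \cite{Ago13,HW08}. Whether some nonmetric condition does as well has been in question since \cite{Wis04}. Munro and Petyt found a $\Csix$ group that is not cocompactly cubulated, although it is $\CAT$ and virtually special, and they record as open whether any $\Cn$ forces cocompact cubulation \cite{MP24}. Munro and Wise introduced the strict $\Csix$ condition, which lies between $\Csix$ and $\mathrm C(7)$, and showed that its complexes have convex walls and convex cores much as cube complexes do \cite{MW25}. They ask whether strict $\Csix$ groups, or hyperbolic $\Csix$ groups, are cocompactly cubulated.

We show that no $\Cn$ condition yields linearity, by cubulation or by any other route.

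\begin{mthm}[\ref{thm:linear}]
\label{mthm:linear}
For every $n$ there is an infinite torsion-free hyperbolic group $G$ with a finite $\Cn$--$\Tfour$ presentation such that, for every $d$ and every commutative ring $R$, every homomorphism $G\to \GL_d(R)$ has finite image.
\end{mthm}

Nor can cubes be replaced by other cells. By a \emph{polyhedral complex} we mean a piecewise Euclidean or piecewise hyperbolic complex with finitely many isometry types of cells. It may have any dimension and need not be locally finite.

\begin{mthm}[\ref{thm:fixedPoints}]
\label{mthm:fixedPoints}
The group $G$ of Theorem~\ref{mthm:linear} fixes a point whenever it acts by isometries on a $\CAT$ polyhedral complex, a Hadamard manifold, or a Hilbert space.
\end{mthm}

In particular, $G$ is not the fundamental group of a nonpositively curved polyhedral complex or of a complete nonpositively curved manifold. It also has property (T), and hence no codimension-one subgroup \cite{NR98}. This answers the cubulation questions of \cite{MP24,MW25} negatively. Both theorems rest on the following general principle, whose terminology is explained in Definition~\ref{def:expanders}.

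\begin{mthm}[\ref{thm:transfer}]
\label{mthm:transfer}
Let $\mathcal Y$ be a class of complete $\CAT$ spaces that admits expanders. For every $n$ there is an infinite torsion-free hyperbolic group with a finite $\Cn$--$\Tfour$ presentation that fixes a point in every isometric action on a member of $\mathcal Y$.
\end{mthm}

We know of no earlier example of a finitely presented $\Csix$ group that is not linear. Nonlinear groups satisfying $\mathrm C(4)$--$\Tfour$ or $\mathrm C(3)$--$\mathrm T(6)$ appear in \cite{Wis07,BCL19}, but these are not hyperbolic. Kapovich obtained infinite hyperbolic groups with no infinite linear quotient from superrigid lattices \cite{Kap05}; see also \cite{CST19}. Recently OpenAI constructed a hyperbolic group that is not residually finite \cite{OAI26a} and one that is not $\CAT$ \cite{OAI26b}, and nonsofic hyperbolic groups followed \cite{ST26,LM26}. None of these is known to us to have a $\Csix$ presentation, and we do not use them.

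Closest to Theorem~\ref{mthm:transfer} are the fixed point theorems for Gromov's random groups \cite{Gro03,Sil03,NS11,IKN12}. Those groups satisfy \emph{graphical} small-cancellation, with an expander of large girth as a relator. The theorems need a bound on the singularities of the target, which is available for Euclidean buildings of a given dimension. Our relators are ordinary words and our expanders may have short cycles. The second point is essential, since expanders of large girth fail to expand with respect to polyhedral complexes \cite{Kon12}. For classical presentations, Pride's groups with property (FA) are an early precedent \cite{Pri83}. We now outline the proofs, section by section.

In Section~\ref{sec:background}, we give a criterion for the $\Cn$ condition (Lemma~\ref{lem:private}) and recall barycenters and expanders.

In Section~\ref{sec:presentations}, we prove Theorem~\ref{mthm:transfer}. The generators are indexed by the vertices of one large expander. Each relator has the form $UV$, where $U$ is read along a walk of $k$ steps, $V$ has length $n$, and $k$ is much larger than $n^2$. The words $U$ overlap heavily, and the words $V$ alone ensure $\Cn$, in the manner of \cite{Rip82,Pri83}. From a well-chosen basepoint, a walk of $k$ steps must travel a distance of order $\sqrt k$, while the relators say that it travels a distance of order at most $n$. This comparison goes back to Gromov \cite{Gro03}. The walk is a variant of the replacement product \cite{RVW02}, and we estimate it with the barycentric martingales used in \cite{MN14,MN15}.

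In Sections~\ref{sec:harmonic} and \ref{sec:expanders}, we show that the spaces in Theorem~\ref{mthm:fixedPoints} admit expanders (Theorem~\ref{thm:expanders}). These are Cayley graphs of finite quotients of a lattice in $\mathrm{Sp}(2,1)$, and the argument follows the harmonic map approach to superrigidity of Corlette and Gromov--Schoen \cite{Cor92,GS92}. We need an estimate that is independent of the target, and the regularity theory of \cite{GS92} does not cover general polyhedral complexes. We replace that theory by a weak form of the Gauss equation (Theorem~\ref{thm:gauss}).

In Section~\ref{sec:representations}, we deduce Theorems~\ref{mthm:linear} and \ref{mthm:fixedPoints}. We end by noting that the sixth powers of our relators define a linear group (Example~\ref{ex:powers}). We do not decide whether $G$ is residually finite, or whether it acts without a fixed point on some other $\CAT$ space.

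\section{Small-cancellation and barycenters}
\label{sec:background}

\subsection*{\S\ Positive presentations}

\begin{definition}
A presentation is \emph{positive} if each relator is a nonempty word in the generators with no inverse letters. We read relators cyclically. A nonempty positive word is a \emph{piece} if it occurs at two different places in the relators, possibly in the same relator. The presentation is $\Cn$ if no cyclic permutation of a relator is a product of fewer than $n$ pieces.

A \emph{corner} is an occurrence of a two-letter word in a relator. It is \emph{private} if that word has no other occurrence.
\end{definition}

A positive word never occurs in the inverse of a relator, so this implies the usual $\Cn$ condition of \cite[ch~V]{LS77}. The $\Tfour$ condition says that the link of the vertex of the presentation complex has no cycle of length three.

\begin{lemma}
\label{lem:private}
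Let $n\geq 7$. Suppose a finite positive presentation has more relators than generators, and each relator has at least $n$ private corners. Then the presentation is $\Cn$--$\Tfour$, and its group is infinite, torsion-free and hyperbolic.
\end{lemma}

\begin{proof}
A piece cannot contain both letters of a private corner consecutively. So a decomposition of a cyclic relator into pieces breaks it at every private corner, and $\Cn$ follows. Each corner joins the terminal end of a generator to the initial end of a generator, so the link is bipartite and $\Tfour$ follows. The group is hyperbolic by \cite{GS90}.

Because of the private corners, no relator is a proper power or a cyclic permutation of another. Hence the presentation complex is aspherical \cite{Lyn66,CCH81} and the group is torsion-free. The Euler characteristic exceeds $1$, so the group is nontrivial and thus infinite.
\end{proof}

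\subsection*{\S\ Barycenters and expanders}

Let $\nu$ be a finitely supported probability measure on a complete $\CAT$ space $Y$. Its \emph{barycenter} $\bary\nu$ is the unique minimizer of $z\mapsto\int d(z,y)^2\,d\nu(y)$. By \cite[prop~4.4, thm~6.3]{Stu03}, for all $z\in Y$ and all such $\nu,\nu'$ we have
\begin{gather}
\int d(z,y)^2\,d\nu(y)\ \geq\ d(z,\bary\nu)^2+\int d(\bary \nu,y)^2\,d\nu(y),\label{eq:variance}\\
d(\bary\nu,\bary\nu')\ \leq\ W_1(\nu,\nu'),\label{eq:contraction}
\end{gather}
where $W_1$ is the transportation distance. For a real function $q\mapsto a_q$ on a finite set $Q$, we write $\|a_q\|$ for its $L^2$-norm with respect to the uniform probability measure.

\begin{definition}
\label{def:expanders}
A finite set $Q$ with permutations $\sigma_1,\ldots,\sigma_D$ is a \emph{$\gamma$-expander for $Y$} if for every map $q\mapsto y_q\in Y$ there is $c\in Y$ with
\[
\|d(y_q,c)\|\leq\gamma\max_i\|d(y_q,y_{\sigma_iq})\|.
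\]
A class $\mathcal Y$ \emph{admits expanders} if, for some fixed $D$ and $\gamma$, there are arbitrarily large sets $Q$ with $D$ permutations that are $\gamma$-expanders for every $Y\in\mathcal Y$.
\end{definition}

This is the notion studied in \cite{MN14,MN15}, with a constant that is uniform over the class.

\section{Presentations from expanders}
\label{sec:presentations}

Fix $n\geq7$ and a class $\mathcal Y$ of complete $\CAT$ spaces admitting expanders with constants $D$ and $\gamma$. Put $m=D+2$, and fix an integer
\begin{equation}\label{eq:k}
k\geq 8mn^2(4\gamma+2)^2.
\end{equation}
Put $L=(k+2n)m^k$. Finally, fix a $\gamma$-expander $(Q,\sigma_1,\ldots,\sigma_D)$ for $\mathcal Y$ with $|Q|>4L+2$.

\subsection*{\S\ The relators}

\begin{definition}
Let $F$ be the free group on $\{x_q:q\in Q\}$. It acts on $F\times Q$ by left multiplication on the first factor. The \emph{moves} are the following $m$ maps of $F\times Q$ to itself, where $1\leq i\leq D$:
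\[
(g,q)\mapsto(g,q),\qquad (g,q)\mapsto(g,\sigma_iq),\qquad (g,q)\mapsto(gx_q,q).
\]
For $q\in Q$ and a sequence $\mu$ of $k$ moves, apply the moves in order to $(1,q)$. The first coordinate of the result is a positive, possibly empty, word $U_{q,\mu}$.
\end{definition}

Each move commutes with $F$ and permutes the second coordinate. Hence, for fixed $\mu$ and $j$, a given generator is appended by the $j$-th move for at most one starting point $q$. So each generator occurs at most $km^k$ times in all the words $U_{q,\mu}$ together.

\begin{lemma}
\label{lem:greedy}
There are positive words $V_{q,\mu}$ of length $n$ such that:
\begin{enumerate}
\item each generator occurs at most $2nm^k$ times in all the words $V_{q,\mu}$ together;
\item in the presentation $\langle\, x_q\mid U_{q,\mu}V_{q,\mu}\,\rangle$, each relator has at least $n$ private corners.
\end{enumerate}
\end{lemma}

\begin{proof}
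We choose the letters of the words $V_{q,\mu}$ one at a time, filling each word from left to right and maintaining (1). A corner is \emph{known} once both its letters are determined. At every stage, each generator occurs at most $L$ times among the determined letters of the relators.

Let $a$ and $a'$ be the cyclic predecessor and successor of the next letter, ignoring either one if it is not yet determined. Choose a generator $b\neq a$ that has been chosen fewer than $2nm^k$ times, such that neither $ab$ nor $ba'$ is the word of a known corner. There are $nm^k|Q|$ choices to make in all, so the limit on usage excludes at most $|Q|/2$ generators. The other requirements exclude at most $2L+1$. Thus $b$ exists.

The new corners differ from all known corners, and $ab\neq ba'$ since $b\neq a$. Hence every corner involving a letter of some $V_{q,\mu}$ is private.
\end{proof}

Let $G=\langle\, x_q\mid U_{q,\mu}V_{q,\mu}\,\rangle$. There are $|Q|$ generators and $m^k|Q|$ relators, so Lemma~\ref{lem:private} applies.

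\subsection*{\S\ Finding a fixed point}

Suppose $G$ acts by isometries on $Y\in\mathcal Y$. The \emph{displacement} of $c\in Y$ is $\disp(c)=\|d(c,x_qc)\|$.

\begin{lemma}
\label{lem:halving}
For each $c\in Y$ there is $c'\in Y$ with $\disp(c')\leq\frac12\disp(c)$ and $d(c,c')\leq k\disp(c)$.
\end{lemma}

\begin{proof}
Write $\disp=\disp(c)$. Define $F$-equivariant maps $f_j:F\times Q\to Y$ as follows. Let $f_0(g,q)=gc$, and let $f_{j+1}(s)$ be the barycenter of the $m$ points obtained by applying a move to $s$ and then applying $f_j$.

Let $s_0=(1,q)$ with $q$ uniformly random, and obtain $s_{i+1}$ from $s_i$ by an independent, uniformly random move. The second coordinate of each $s_i$ is uniformly distributed. So, by equivariance,
\[
\delta_j=\EE\, d\big(f_{j+1}(s_i),f_j(s_{i+1})\big)^2
\]
does not depend on $i$. Applying \eqref{eq:variance} with $z=c$, conditionally on $s_i$, gives
\[
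\EE\,d\big(c,f_j(s_{i+1})\big)^2\geq \EE\,d\big(c,f_{j+1}(s_i)\big)^2+\delta_j.
\]
Summing over the pairs with $i+j=l-1$, we get for every $l$ that
\begin{equation}\label{eq:telescope}
\EE\,d\big(c,f_l(s_0)\big)^2+\sum_{j<l}\delta_j\ \leq\ \EE\,d\big(c,f_0(s_l)\big)^2 .
\end{equation}

We now use the relators. We have $f_0(s_k)=U_{q,\mu}c=V_{q,\mu}^{-1}c$, where $(q,\mu)$ is uniformly random. Also $d(c,V_{q,\mu}^{-1}c)^2\leq n\sum_b d(c,bc)^2$, where $b$ runs over the letters of $V_{q,\mu}$. By Lemma~\ref{lem:greedy}(1), the right side of \eqref{eq:telescope} is at most $2n^2\disp^2$ when $l=k$. Hence $\delta_j\leq 2n^2\disp^2/k$ for some $j<k$. Put $\eps=\sqrt{m\delta_j}$. By \eqref{eq:k}, we have $(4\gamma+2)\eps\leq\disp/2$.

Let $y_q=f_j(1,q)$ and $y'_q=f_{j+1}(1,q)$. Listing the moves gives
\[
\eps^2=\|d(y'_q,y_q)\|^2+\sum_i\|d(y'_q,y_{\sigma_iq})\|^2+\|d(y'_q,x_qy_q)\|^2.
\]
Thus $\|d(y_q,y_{\sigma_iq})\|\leq2\eps$ for each $i$, and $\|d(y_q,x_qy_q)\|\leq2\eps$. Since $Q$ is a $\gamma$-expander for $Y$, there is $c'$ with $\|d(y_q,c')\|\leq2\gamma\eps$. Therefore
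\[
\disp(c')\leq 2\|d(y_q,c')\|+\|d(y_q,x_qy_q)\|\leq(4\gamma+2)\eps\leq\disp/2 .
\]

Finally, $d(f_0(s_i),f_0(s_{i+1}))$ has $L^2$-norm at most $\disp$ for each $i$. So \eqref{eq:telescope} with $l=j$ gives $\|d(c,y_q)\|\leq j\disp$. Hence $d(c,c')\leq j\disp+2\gamma\eps\leq k\disp$.
\end{proof}

\begin{theorem}
\label{thm:transfer}
The group $G$ is infinite, torsion-free and hyperbolic, and its presentation is $\Cn$--$\Tfour$. Every isometric action of $G$ on a member of $\mathcal Y$ has a fixed point.
\end{theorem}

\begin{proof}
The first sentence follows from Lemmas~\ref{lem:private} and \ref{lem:greedy}. Iterating Lemma~\ref{lem:halving} gives a Cauchy sequence whose displacements tend to zero. Its limit is fixed by every generator.
\end{proof}

\section{Harmonic maps to polyhedral cones}
\label{sec:harmonic}

\subsection*{\S\ Polyhedral cones}

\begin{definition}
A \emph{polyhedral cone} $Y$ is the Euclidean cone on a $\mathrm{CAT}(1)$ piecewise spherical complex with finitely many isometry types of cells. We denote its apex by $0$ and put $|y|=d(y,0)$. The \emph{cells} of $Y$ are the apex and the open cones on the open cells of the spherical complex.
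\end{definition}

We refer to \cite[ch~I.5, I.7, II.3, II.5]{BH99} for the following facts. A polyhedral cone is a complete $\CAT$ space. Euclidean spaces are polyhedral cones, and so are the tangent cones of a $\CAT$ polyhedral complex.

Let $y$ lie in a cell $\sigma$ of a polyhedral cone $Y$, and let $\Euc$ be the Euclidean vector space spanned by $\sigma$. Then a ball about $y$ is isometric to a ball about $(y,0)$ in $\Euc\times Y'$, where $Y'$ is a polyhedral cone with $\dim Y'\leq\dim Y-\dim\sigma$. Within this ball, cells of $Y$ correspond to products of $\Euc$ with cells of $Y'$, and $|(a,b)|^2=|a|^2+|b|^2$.

\subsection*{\S\ Harmonic maps and their models}

We use the energy of Korevaar and Schoen \cite{KS93}. A locally Lipschitz map $f$ from a Riemannian manifold to a complete $\CAT$ space determines a quadratic form at almost every point. Its value on a vector field is the squared speed of $f$ along the flow lines. The trace of this form is $|df|^2$, and the \emph{energy} is $E(f)=\int|df|^2$. A map is \emph{harmonic} if it is locally Lipschitz and minimizes energy on small balls, given its boundary values. We need two results.

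\begin{theorem}[{\cite[thm~2.2, \S2.4]{KS93}}]
\label{thm:KS}
Let $Y$ be a complete $\CAT$ space.
\begin{enumerate}
\item Let $N$ be a compact connected Riemannian manifold with nonempty smooth boundary, and let $f:N\to Y$ be Lipschitz. There is a map $u:N\to Y$, harmonic in the interior, with the same boundary trace as $f$ and with $E(u)\leq E(f)$.
\item If $u$ and $u'$ are harmonic maps to $Y$ with the same domain, then $d(u,u')^2$ is weakly subharmonic.
\end{enumerate}
\end{theorem}

For the rest of this section, $u:\Omega\to Y$ is a harmonic map to a polyhedral cone. We assume that near each point of $\Omega$ there are Killing fields spanning the tangent space.

\begin{definition}[Models]
Let $x\in\Omega$, and let $\Euc\times Y'$ be the local product at $u(x)$. On a small ball $B$ about $x$ we write $u=(v,w)$, with $v:B\to\Euc$ and $w:B\to Y'$. We call $v$ the \emph{model} of $u$ at $x$.
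\end{definition}

Projection onto a closed ball does not increase energy, so $(v,w)$ is harmonic as a map to all of $\Euc\times Y'$. Energy is additive on products, so $v$ and $w$ are harmonic. In particular, $v$ is smooth. At any other point of $B$, the model of $u$ is the pair consisting of $v$ and the model of $w$.

Thus $v$ is the model at every point of $\Sigma=\{w=0\}$. The set $\Sigma$ is relatively open among the points mapped to cells of dimension $\dim\Euc$, so countably many such sets cover $\Omega$. Any expression in the derivatives of $v$ that is invariant under isometries of $\Euc$ therefore defines a Borel function on $\Omega$: at each point, evaluate it using the model at that point. We denote this function by the expression itself. For example, we put
\[
\Lambda=1+|\nabla dv|.
\]
We will often use that the gradient of a Sobolev function vanishes almost everywhere on its zero set.

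\begin{lemma}
\label{lem:models}
Let $X,X'$ be smooth vector fields on $\Omega$, and let $\rho=\frac12|u|^2$.
\begin{enumerate}
\item The speed of $u$ along $X$ equals $|Xv|$ almost everywhere.
\item The function $\langle Xv,X'v\rangle$ lies in $L^\infty_\loc\cap W^{1,2}_\loc$. Almost everywhere, its gradient is obtained by differentiating in the model.
\item $\Lambda\in L^2_\loc$.
\item $\rho\in W^{2,2}_\loc$. Almost everywhere, its derivatives of order at most two are those of $\frac12|v|^2$, computed in the model.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=(v,w)$ on a ball $B$ as above. The Lipschitz function $|w|$ has derivative zero at almost every point of $\Sigma$. This proves (1).

Let $X$ be a local Killing field with flow $\theta_s$, and let $\kappa_u$ be the function $|Xv|^2$ defined by the models of $u$. By Theorem~\ref{thm:KS}(2), the nonnegative functions $s^{-2}d(u,u\circ\theta_s)^2$ are subharmonic. They are locally uniformly bounded, so Caccioppoli's inequality bounds them in $W^{1,2}_\loc$. They converge almost everywhere to $\kappa_u$ as $s\to0$. Hence $\kappa_u\in L^\infty_\loc\cap W^{1,2}_\loc$, and $\Delta\kappa_u$ is a nonnegative Radon measure. The same holds for $w$.

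On $B$ we have $\kappa_u=|Xv|^2+\kappa_w$, where $v$ is now the fixed smooth map. As $\kappa_w$ vanishes on $\Sigma$, we get $d\kappa_u=d|Xv|^2$ almost everywhere on $\Sigma$. This proves (2) when $X=X'$ is a Killing field. The general case follows by polarization, since Killing fields span. Moreover, $Xv$ is harmonic, so $\Delta\kappa_u\geq2|d(Xv)|^2$ as measures on $B$. Partition a compact set into countably many Borel sets, each contained in a set $\Sigma$. Summing over them shows that the function $|d(Xv)|$ defined by the models is in $L^2_\loc$. Using Killing fields that span, we obtain (3).

For a smooth function $\lambda>0$, let $\lambda u$ be the map obtained by scaling in the cone. The formula for the cone metric gives
\[
|d(\lambda u)|^2=\lambda^2|du|^2+2\lambda\langle d\lambda,d\rho\rangle+2\rho|d\lambda|^2 .
\]
Take $\lambda=1+s\eta$ with $\eta$ supported in a small ball, and differentiate the energy at $s=0$. This shows that $\Delta\rho=|du|^2$ weakly. The right side is locally bounded, so $\rho\in W^{2,2}_\loc$. On $B$ we have $\rho=\frac12|v|^2+\frac12|w|^2$. The last term is likewise in $W^{2,2}_\loc$ and vanishes on $\Sigma$. So its first and second derivatives vanish almost everywhere on $\Sigma$, which proves (4).
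\end{proof}

\subsection*{\S\ The Gauss equation}

Fix a coordinate chart and two coordinate fields $\partial_k,\partial_l$. In terms of the models, put
\[
\xi=\partial_kv,\qquad\xi'=\partial_lv,\qquad\alpha=\langle\xi,d\xi'\rangle,\qquad\omega=\langle d\xi\wedge d\xi'\rangle .
\]
By Lemma~\ref{lem:models}, $\alpha$ is a $1$-form in $L^2_\loc$ and $\omega$ is a $2$-form in $L^1_\loc$. Within each model we have $d\alpha=\omega$. The next theorem says that the singularities of $Y$ contribute no further term.

\begin{theorem}
\label{thm:gauss}
We have $d\alpha=\omega$ in the sense of distributions.
\end{theorem}

\begin{proof}
We work in a relatively compact part of the chart, with Lebesgue measure, and integrate forms coefficient by coefficient. A \emph{test function} is a bounded, compactly supported function in $W^{1,2}$. We must show that
\[
T(\eta)=\int\big(d\eta\wedge\alpha+\eta\,\omega\big)
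\]
vanishes for every test function $\eta$. On any open set, this follows by mollification from the case of smooth $\eta$.

We induct on $\dim Y$, the case of a point being trivial. Let $Z=u^{-1}(0)$. Near a point outside $Z$ we have $u=(v,w)$, where $v$ is smooth and $w$ maps to a cone of smaller dimension. The forms $\alpha$ and $\omega$ of $u$ are the sums of those of $v$ and $w$. By induction and a partition of unity, $T(\eta)=0$ whenever the support of $\eta$ misses $Z$.

Let $A=|\xi\wedge\xi'|^2=|\xi|^2|\xi'|^2-\langle\xi,\xi'\rangle^2$. We treat $Z$ in three steps, according to the rank of $(\xi,\xi')$. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $u$, $\eta$ and $\delta$, but not on $\eps$ or $j$.

\smallskip\noindent
\emph{Step 1. If $\eta$ vanishes on $\{A<\delta\}$ for some $\delta>0$, then $T(\eta)=0$.}
We prove a Hardy inequality, by an argument modeled on the monotonicity formula for surfaces with square-integrable curvature \cite{Sim93}. Put $r=|u|$ and consider the bounded $W^{1,2}$ vector field
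\[
P=\big(|\xi'|^2\partial_k\rho-\langle\xi,\xi'\rangle\partial_l\rho\big)\partial_k+\big(|\xi|^2\partial_l\rho-\langle\xi,\xi'\rangle\partial_k\rho\big)\partial_l .
\]
By Lemma~\ref{lem:models}(4), we have $\partial_k\rho=\langle v,\xi\rangle$ and $\partial_l\rho=\langle v,\xi'\rangle$, where $|v|=r$. The second derivatives $\partial_k^2\rho$, $\partial_k\partial_l\rho$, $\partial_l^2\rho$ equal $|\xi|^2$, $\langle\xi,\xi'\rangle$, $|\xi'|^2$ up to errors $O(r\Lambda)$. Hence
\[
|P|\lesssim r,\qquad \Div P=2A+O(r\Lambda),\qquad P\rho=\big|\langle v,\xi\rangle\xi'-\langle v,\xi'\rangle\xi\big|^2\leq Ar^2 .
\]
Choose $r_0$ so that $\ell=\log(r_0/r)\geq1$ throughout. For small $\eps>0$, let $\theta(r)=r^{-2}\ell^{-1}$ when $r\geq\eps$, and let $\theta(r)=\theta(\eps)$ when $r\leq\eps$. Then $\theta'\leq0$ and $2\theta+r\theta'\geq(r\theta)^2$. Consequently
\[
\Div(\theta P)\geq A(2\theta+r\theta')-O(r\theta\Lambda)\geq A(r\theta)^2-O(r\theta\Lambda).
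\]
Multiply by $\eta^2$ and integrate by parts to get
\[
\delta\int\eta^2(r\theta)^2\lesssim\int|\eta|\,r\theta\,\big(\Lambda+|d\eta|\big).
\]
By Cauchy--Schwarz, $\int\eta^2(r\theta)^2$ is bounded independently of $\eps$. Therefore
\begin{equation}\label{eq:hardy}
\int_{r>0}\frac{\eta^2}{r^2\ell^2}<\infty .
\end{equation}
Let $\psi_j=\min\{1,\max\{0,2-\ell/j\}\}$, a Lipschitz function vanishing near $Z$. Then $T(\eta\psi_j)=0$. We have $|d\psi_j|\lesssim1/(r\ell)$, and $d\psi_j$ is supported where $j\leq\ell\leq2j$. So $\eta\,d\psi_j\to0$ in $L^2$ by \eqref{eq:hardy}. Also $\psi_j\to1$ off $Z$, while $\alpha$ and $\omega$ vanish on $Z$. Hence $T(\eta)=\lim T(\eta\psi_j)=0$.

\smallskip\noindent
\emph{Step 2. If $\eta$ vanishes on $\{|\xi|<\delta\}$ for some $\delta>0$, then $T(\eta)=0$.}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. By Step~1, $T(\eta)=T(\eta_\eps)$, where $\eta_\eps=\eta\cdot(1-\chi(A/\eps^2))$.

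The functions $a=\max\{|\xi|,\delta/2\}$ and $b=\langle\xi,\xi'\rangle/a$ are bounded and in $W^{1,2}$, with $|da|,|db|\lesssim\Lambda$. Where $|\xi|\geq\delta$, let $\zeta$ be the component of $\xi'$ orthogonal to $\xi$. There $A=a^2|\zeta|^2$, and a computation in the model gives
\[
\alpha=a\,db-\langle d\xi,\zeta\rangle,\qquad\omega=da\wedge db+\langle d\xi\wedge d\zeta\rangle .
\]
The terms involving $a$ and $b$ contribute $\int d(\eta_\eps a)\wedge db$ to $T(\eta_\eps)$. This is zero, since $\eta_\eps a$ is a test function and $b\in W^{1,2}$. Thus
\[
T(\eta)=-\int d\eta_\eps\wedge\langle d\xi,\zeta\rangle+\int\eta_\eps\langle d\xi\wedge d\zeta\rangle .
\]
We have $|\zeta|\lesssim\eps$ where $\eta_\eps\neq0$, and $|dA|\lesssim\sqrt A\,\Lambda$. So the first integral is bounded by a constant times
\begin{equation}\label{eq:error}
\eps\int\Lambda\,|d\eta|+\int_{\eps^2\leq A\leq2\eps^2}\Lambda^2,
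\end{equation}
which tends to $0$ with $\eps$. By dominated convergence, the second integral tends to the integral of $\eta\langle d\xi\wedge d\zeta\rangle$ over $\{A=0\}$. This vanishes, because in each model $d\zeta=0$ almost everywhere on $\{\zeta=0\}$.

\smallskip\noindent
\emph{Step 3. $T(\eta)=0$ for every $\eta$.}
By Step~2, $T(\eta)=T(\eta_\eps)$, where now $\eta_\eps=\eta\cdot(1-\chi(|\xi|^2/\eps^2))$. We have $|\alpha|\lesssim|\xi|\Lambda$ and $|d|\xi|^2|\lesssim|\xi|\Lambda$. So $\int d\eta_\eps\wedge\alpha$ is bounded as in \eqref{eq:error}, with $|\xi|^2$ in place of $A$. The integral $\int\eta_\eps\omega$ tends to the integral of $\eta\omega$ over $\{\xi=0\}$, where $d\xi=0$ almost everywhere. Letting $\eps\to0$ completes the proof.
\end{proof}

\section{Expanders for polyhedral complexes}
\label{sec:expanders}

\subsection*{\S\ A Bochner inequality}

Let $\HH$ be the quaternionic hyperbolic plane. It has real dimension $8$, and we scale it to have sectional curvatures in $[-4,-1]$. Locally there are orthogonal almost complex structures $J_1,J_2,J_3$ satisfying the quaternion relations. The tensor $\sum_a J_a\otimes J_a$ is globally defined, parallel, and invariant under $\mathrm{Sp}(2,1)$. Put $J_0=\mathrm{id}$. The curvature $R(X,Y)=\nabla^2_{X,Y}-\nabla^2_{Y,X}$ is given by the following formula \cite{Ish74}:
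\[
R(X,Y)Z=\sum_{a=0}^3\big(\langle J_aX,Z\rangle J_aY-\langle J_aY,Z\rangle J_aX\big)+2\sum_{a=1}^3\langle J_aX,Y\rangle J_aZ .
\]
For an orthonormal frame $e_1,\ldots,e_8$ and $b\in\{1,2,3\}$, it follows that
\begin{equation}\label{eq:curvature}
\Ric(Z,Z)=-16|Z|^2,\qquad\sum_iR(e_i,J_be_i)Z=16\,J_bZ .
\end{equation}
In the second identity, the first sum in $R$ contributes $2\sum_{a=0}^3J_aJ_bJ_a^{-1}Z=0$.

We work on $\HH\times\R$, with $t$ the coordinate on $\R$. In this subsection $\nabla\phi$ and $\Delta\phi$ denote the gradient and Laplacian of $\phi$ along $\HH$, while $\Div$ is the divergence on $\HH\times\R$. We set $J_a\partial_t=0$ for $a\geq1$. For a smooth function $\phi$ with Hessian $\mathsf h$ on $\HH\times\R$, define functions $e,p$ and a vector field $W$ by
\[
e=|\nabla\phi|^2,\qquad p=|\nabla\phi_t|^2,\qquad\langle W,X\rangle=\mathsf h(X,\nabla\phi)+\sum_{a=1}^3\mathsf h(J_aX,J_a\nabla\phi).
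\]
For a map to a Euclidean space, we sum each of these over the components. The following is a version of Corlette's Bochner formula \cite{Cor92}.

\begin{lemma}
\label{lem:bochner}
For a harmonic map from an open subset of $\HH\times\R$ to a Euclidean space, $\Div W\geq8e+p$ and $|\langle W,\partial_t\rangle|\leq\sqrt{ep}$.
\end{lemma}

\begin{proof}
It suffices to treat a harmonic function $\phi$. We have $\langle W,\partial_t\rangle=\langle\nabla\phi_t,\nabla\phi\rangle$, which gives the second claim. Since $\phi_{tt}=-\Delta\phi$,
\begin{equation}\label{eq:vertical}
\partial_t\langle W,\partial_t\rangle=p-\langle\nabla\Delta\phi,\nabla\phi\rangle .
\end{equation}
Let $h$ be the restriction of $\mathsf h$ to the tangent bundle of $\HH$, and let $h^*=\sum_{a=0}^3h(J_a\cdot,J_a\cdot)$. Then $h^*/4$ is the average of $h$ over the group $\{\pm J_a\}$. This averaging is an orthogonal projection, so $\langle h^*,h\rangle\geq0$. As $\sum_aJ_a\otimes J_a$ is parallel, the divergence of the part of $W$ tangent to $\HH$ is
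\[
\langle h^*,h\rangle+\sum_{a=0}^3\sum_{i=1}^8\big\langle\nabla^2_{e_i,J_ae_i}\nabla\phi,\,J_a\nabla\phi\big\rangle .
\]
The term $a=0$ equals $\langle\nabla\Delta\phi,\nabla\phi\rangle+\Ric(\nabla\phi,\nabla\phi)$. For $a\geq1$, replacing the frame $e_i$ by $J_ae_i$ shows that $\sum_i\nabla^2_{e_i,J_ae_i}=\frac12\sum_iR(e_i,J_ae_i)$. By \eqref{eq:curvature}, each of these three terms equals $8e$. So the displayed expression is at least $\langle\nabla\Delta\phi,\nabla\phi\rangle-16e+24e$. Now add \eqref{eq:vertical}.
\end{proof}

\begin{lemma}
\label{lem:weakBochner}
Let $u$ be a harmonic map from an open subset of $\HH\times\R$ to a polyhedral cone, and define $e$, $p$ and $W$ by its models. Then the distribution $\Div W$ lies in $L^1_\loc$, and both inequalities of Lemma~\ref{lem:bochner} hold almost everywhere.
\end{lemma}

\begin{proof}
Extend $e_1,\ldots,e_8$ by $e_9=\partial_t$. For a harmonic function $\phi$, put $\phi_i=\langle\nabla\phi,e_i\rangle$. Since $\mathsf h$ has trace zero,
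\[
\langle W,e_i\rangle=\sum_{j=1}^9\mathsf h\Big(e_j,\ \phi_je_i-\phi_ie_j+\sum_{a=1}^3\langle J_ae_i,e_j\rangle J_a\nabla\phi\Big).
\]
The second argument of $\mathsf h$ is linear in $d\phi$ and antisymmetric in $i$ and $j$. So in local coordinates, for every harmonic map $v$ to a Euclidean space, the components of $W$ times the volume density have the form
\[
\sum_{j,k,l}B^{ijkl}\langle\partial_kv,\partial_j\partial_lv\rangle+\sum_{k,l}C^{ikl}\langle\partial_kv,\partial_lv\rangle .
\]
Here $B$ and $C$ are smooth and independent of $v$, and $B^{ijkl}=-B^{jikl}$.

Apply this to the models of $u$, and take the divergence in the sense of distributions. Write $\alpha^{kl}_j=\langle\partial_kv,\partial_j\partial_lv\rangle$. By antisymmetry, derivatives of these functions appear only in the combinations $\partial_i\alpha^{kl}_j-\partial_j\alpha^{kl}_i$. By Theorem~\ref{thm:gauss}, each such combination is the $L^1_\loc$ function obtained by differentiating in the models. The same holds for the derivatives of $\langle\partial_kv,\partial_lv\rangle$, by Lemma~\ref{lem:models}(2). Hence $\Div W$ is an $L^1_\loc$ function that agrees almost everywhere with the divergence computed in the model. Lemma~\ref{lem:bochner} applies to each model.
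\end{proof}

\subsection*{\S\ A Poincar\'e inequality}

\begin{theorem}
\label{thm:poincare}
Let $\Gamma$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$, let $M=\Gamma\backslash\HH$, and let $f:M\to Y$ be a Lipschitz map to a polyhedral cone. Then there is $c\in Y$ with
\[
\int_Md(f,c)^2\leq4\pi^2E(f).
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:KS}(1) to the map $(x,t)\mapsto f(x)$ on $M\times[0,\pi]$. We obtain a harmonic map $u$ with boundary values $f$ on both ends and with $E(u)\leq\pi E(f)$. The slices $u^t=u(\cdot,t)$ are Lipschitz for $0<t<\pi$. By Lemma~\ref{lem:models}(1), $E(u^t)=\int_Me(x,t)\,dx$ for almost every $t$.

Let $\beta(t)$ be Lipschitz with compact support in $(0,\pi)$. By Lemma~\ref{lem:weakBochner},
\[
\int\beta^2(8e+p)\leq-\int2\beta\beta'\langle W,\partial_t\rangle\leq\int2|\beta\beta'|\sqrt{ep}\leq\int\beta^2p+\int\beta'^2e .
\]
The function $p$ is locally integrable, so we may cancel it. Taking $\beta=\max\{\sin t-\eps,0\}$ and letting $\eps\to0$ gives
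\[
8\int_0^\pi\sin^2t\;E(u^t)\,dt\leq\int_0^\pi E(u^t)\,dt\leq\pi E(f).
\]
Since $\int_0^\pi\sin^2t\,dt=\pi/2$, some slice $f_1=u^t$ has $E(f_1)\leq E(f)/4$. Integrating along the segments $\{x\}\times[0,t]$ gives
\[
\int_Md(f,f_1)^2\leq\pi E(u)\leq\pi^2E(f).
\]

Iterating, we get Lipschitz maps $f=f_0,f_1,f_2,\ldots$ with $E(f_j)\leq4^{-j}E(f)$, where the $L^2$-distance from $f_j$ to $f_{j+1}$ is at most $2^{-j}\pi E(f)^{1/2}$. They converge in $L^2$ to a map $f_\infty$ at distance at most $2\pi E(f)^{1/2}$ from $f$. For $z\in Y$, the real functions $d(f_j,z)$ have energies tending to zero, so $d(f_\infty,z)$ is constant almost everywhere. Let $z$ run over a countable dense subset of the union of the images of the $f_j$. It follows that $f_\infty$ is almost everywhere equal to a point $c$.
\end{proof}

\subsection*{\S\ Finite quotients of a lattice}

\begin{theorem}
\label{thm:expanders}
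The class of all $\CAT$ polyhedral complexes, Hadamard manifolds and Hilbert spaces admits expanders.
\end{theorem}

\begin{proof}
Fix a torsion-free cocompact lattice $\Gamma$ in $\mathrm{Sp}(2,1)$ \cite{Bor63}. Choose a smooth compactly supported function $\varphi\geq0$ on $\HH$ whose translates $\varphi_g(x)=\varphi(g^{-1}x)$, for $g\in\Gamma$, sum to $1$. Let $O=\{\varphi>0\}$, and let $S$ be the finite set of $s\in\Gamma$ with $sO\cap O\neq\emptyset$.

The group $\Gamma$ is infinite and residually finite, so it has arbitrarily large finite quotients $Q=\Gamma/\Gamma'$. We equip $Q$ with the permutations $q\mapsto qs$ for $s\in S$. We show that $Q$ is a $\gamma$-expander for every space in the class, where $\gamma$ depends only on $\varphi$ and $S$.

First let $Y$ be a polyhedral cone, and let $q\mapsto y_q$ be a map $Q\to Y$. Put $a_q=\max_{s\in S}d(y_q,y_{qs})$, and regard $y$ and $a$ also as functions on $\Gamma$. Define
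\[
f(x)=\bary\Big(\sum_{g\in\Gamma}\varphi_g(x)\,\delta_{y_g}\Big).
\]
This map descends to $M=\Gamma'\backslash\HH$. For $x\in gO$, only the terms indexed by $gS$ are nonzero, and the corresponding points lie within $a_g$ of $y_g$. By \eqref{eq:contraction}, on $gO$ we have $d(f,y_g)\leq a_g$, and $f$ is $\lambda a_g$-Lipschitz, where $\lambda=|S|\operatorname{Lip}(\varphi)$. Thus $|df|^2\leq8\lambda^2a_g^2$ on $gO$.

Let $g$ run over coset representatives for $\Gamma/\Gamma'$, and put $I=\int_\HH\varphi$. The integral of a function over $M$ equals the sum of its integrals over $\HH$ against the $\varphi_g$. Hence $E(f)\leq8\lambda^2I\sum_qa_q^2$. For the point $c$ given by Theorem~\ref{thm:poincare},
\[
I\sum_qd(y_q,c)^2\leq2I\sum_qa_q^2+2\int_Md(f,c)^2\leq(2+64\pi^2\lambda^2)\,I\sum_qa_q^2 .
\]
Since $\|a_q\|^2\leq|S|\max_s\|d(y_q,y_{qs})\|^2$, the set $Q$ is a $\gamma$-expander for $Y$ with $\gamma^2=(2+64\pi^2\lambda^2)|S|$.

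This covers Euclidean spaces. It also covers Hilbert spaces, in which finitely many points span a Euclidean space. Finally, let $Y$ be a $\CAT$ polyhedral complex or a Hadamard manifold. Following Wang \cite{Wan98,IN05}, we pass to the tangent cone at the barycenter $c$ of the points $y_q$. This is a polyhedral cone. The logarithm map to it is $1$-Lipschitz and sends $y_q$ to a point $\xi_q$ with $|\xi_q|=d(c,y_q)$.

Every direction $\xi$ at $c$ is tangent to a geodesic. So the first variation formula \cite[II.3.6]{BH99} at the minimizer $c$ gives $\sum_q|\xi_q|\cos\angle(\xi,\xi_q)\leq0$. By the formula for the cone metric, the apex therefore minimizes $z\mapsto\|d(\xi_q,z)\|$. Hence
\[
\|d(y_q,c)\|=\min_z\|d(\xi_q,z)\|\leq\gamma\max_s\|d(\xi_q,\xi_{qs})\|\leq\gamma\max_s\|d(y_q,y_{qs})\|.\qedhere
\]
\end{proof}

\section{Linear representations}
\label{sec:representations}

\subsection*{\S\ Fixed points and finite images}

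Fix $n\geq7$, which also covers all smaller $n$. Let $G$ be the group obtained by applying Theorem~\ref{thm:transfer} to the class in Theorem~\ref{thm:expanders}. It is infinite, torsion-free and hyperbolic, and has a finite $\Cn$--$\Tfour$ presentation. The next theorem is immediate, with property (T) following from the Delorme--Guichardet theorem \cite[thm~2.12.4]{BHV08}.

\begin{theorem}
\label{thm:fixedPoints}
Every isometric action of $G$ on a $\CAT$ polyhedral complex, a Hadamard manifold or a Hilbert space has a fixed point. In particular, $G$ has property \textup{(T)}.
\end{theorem}

The passage from fixed points to representations is standard. We include it because it uses buildings of every dimension and over every local field.

\begin{theorem}
\label{thm:linear}
For every $d$ and every commutative ring $R$, every homomorphism $\rho:G\to\GL_d(R)$ has finite image.
\end{theorem}

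\begin{proof}
If $R=\C$, then $G$ fixes a point of the Hadamard manifold $\GL_d(\C)/\mathrm U(d)$. So $\rho(G)$ is conjugate into $\mathrm U(d)$.

If $R$ is a nonarchimedean local field, then $G$ fixes a point of the Bruhat--Tits building of $\mathrm{PGL}_d(R)$. Point stabilizers are compact, so for each $g\in G$ the eigenvalues of $\rho(g)$ have equal absolute values. The action of $G$ on $\R$ by the translations $\log|\det\rho(g)|$ also has a fixed point. Hence these absolute values are $1$.

Now let $R$ be any field, which we may assume is finitely generated. By a lemma of Tits \cite[lem~4.1]{Tit72}, if $\lambda$ has infinite multiplicative order in a finitely generated field, then that field embeds in a local field in which $|\lambda|\neq1$. By the two cases above, every eigenvalue of every $\rho(g)$ is a root of unity. So some power of $\rho(g)$ is unipotent. In positive characteristic, unipotent matrices have finite order. In characteristic zero, $R$ embeds in $\C$, and the only unipotent matrix in $\mathrm U(d)$ is the identity. In either case $\rho(G)$ is a finitely generated linear torsion group, and is finite by Schur's theorem \cite[cor~4.9]{Weh73}.

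Finally, let $R$ be any commutative ring, which we may assume is finitely generated. Its nilradical $\mathfrak n$ is nilpotent, and $R/\mathfrak n$ embeds in a finite product of fields. So a finite-index subgroup $G_1$ of $G$ maps into the nilpotent group of matrices congruent to $1$ modulo $\mathfrak n$. The group $G_1$ is finitely generated, and has finite abelianization by property (T). Hence $\rho(G_1)$ is finite.
\end{proof}

\begin{corollary}
For each $d$ there is a bound on the order of the image of $G$ in $\GL_d(K)$ that is independent of the field $K$.
\end{corollary}

\begin{proof}
Otherwise, take the product of a sequence of representations with images of unbounded order. This is a representation over a product of fields with infinite image.
\end{proof}

\subsection*{\S\ Powers of relators}

Long pieces are what separate $G$ from the groups of the metric theory. The following example shows how little it takes to cross back.

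\begin{example}
\label{ex:powers}
Replace each relator $r$ of $G$ by $r^6$, and call the resulting group $\widehat G$. A subword of the cyclic word $r^6$ of length at least $|r|$ contains a private corner of $r$. It therefore determines $r$, and determines its own position modulo $|r|$. With the usual convention for proper powers, such a subword is not a piece. So the new presentation is $\Cmet$. By \cite{Wis04,Ago13,HW08}, the group $\widehat G$ is cocompactly cubulated and embeds in $\GL_d(\Z)$ for some $d$, while its quotient $G$ has no infinite linear image.
\end{example}

\begin{remark}
It appears to be open whether the class of all complete $\CAT$ spaces admits expanders \cite{MN15,EMN19}. If it does, then Theorem~\ref{thm:transfer} gives, for every $n$, an infinite finitely presented $\Cn$ group that fixes a point in every isometric action on a complete $\CAT$ space.
\end{remark}

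\end{document}
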